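\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\gp}{{\mathfrak p}}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Jcal}{\mathcal J}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\Ycal}{\mathcal Y}
\newcommand{\bfP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ab}{{\textup{ab}}}
\newcommand{\tors}{{\textup{tors}}}
\newcommand{\hhat}{{\hat h}}
\newcommand{\lhat}{\hat\lambda}
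\newcommand{\avol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title[Growth and Uniformity of the Canonical Height]
{Growth and Uniformity of the Canonical Height over Abelian Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A/K$ be an abelian variety over a number field, let
$P\in A(K^\ab)$ be a nontorsion point, and let $D$ be its degree modulo
torsion. Baker and Silverman showed that $\hhat(P)$ is bounded away
from zero. We prove that
$\hhat(P)\gg(\log\log\log 16D)^{1-\epsilon}$, and that
$\hhat(P)\gg\log\log 3D$ if few primes ramify in $K(P)$. For an
elliptic curve we also prove that $\hhat(P)\ge(s+2)^{-C[K:\QQ]}$, where
$C$ is absolute and $s$ is the number of primes in the denominator of
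the $j$-invariant.
\end{abstract}

\maketitle

\section{Introduction}

Let $E/K$ be an elliptic curve over a number field.
Silverman~\cite{Silverman}, completing work of Baker~\cite{Baker},
showed that the canonical heights of the nontorsion points of
$E(K^\ab)$ are bounded below by a positive constant $C(E/K)$. The two
authors then extended this to abelian varieties~\cite{BakerSilverman}.
We strengthen the theorem in two directions. First we replace the
constant by an explicit unbounded function of the degree of the point.
Then we show that the constant depends very little on $E$ and $K$.

An abelian variety with complex multiplication may have torsion points
of arbitrarily large degree in $K^\ab$, so we measure degrees modulo
torsion and put
$$
  D(P)=\min_{n\ge1}\,[K(nP):K].
$$

\begin{theorem}\label{thm:main}
Let $A/K$ be an abelian variety over a number field, let $\hhat$ be the
canonical height attached to a symmetric ample line bundle $\Lcal$, and
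let $0<\epsilon<1$. There is a constant $c=c(A/K,\Lcal,\epsilon)>0$
such that
$$
  \hhat(P)\ge c\,\bigl(\log\log\log 16D(P)\bigr)^{1-\epsilon}
$$
for all nontorsion $P\in A(K^\ab)$.
\end{theorem}

One logarithm can be saved unless nearly all of the small primes
ramify.

\begin{theorem}\label{thm:unram}
There is a constant $c=c(A/K,\Lcal)>0$ such that every nontorsion
$P\in A(K^\ab)$ satisfies
$$
  \hhat(P)\ge c\sum_{\gp}\frac{\log \mathrm N\gp}{\mathrm N\gp},
$$
the sum being over the primes of $K$ that are unramified in $K(P)$ and
have norm at most $(\log D(P))^{1/13}$.
\end{theorem}

By Mertens' theorem, this gives $\hhat(P)\gg\log\log 3D(P)$ whenever at
most $(\log D(P))^{1/14}$ primes ramify in $K(P)$. The same bound
follows in any abelian extension ramified at finitely many primes. It
also follows when $[K(P):K]$ is a prime $\ell$, since every ramified
prime then has norm at least $\ell$.

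\begin{theorem}\label{thm:uniform}
There is an absolute constant $C$ with the following property. Let
$E/K$ be an elliptic curve over a number field, and let $s$ be the
number of rational primes above which $j(E)$ fails to be integral. Then
every nontorsion $P\in E(K^\ab)$ satisfies
$$
  \hhat(P)\ge (s+2)^{-C[K:\QQ]}.
$$
\end{theorem}

Thus for integral $j$-invariant, the case that~\cite{Silverman} was
written to settle, the constant depends on nothing but $[K:\QQ]$.

\begin{remark}
If $E$ has no complex multiplication, then $E(K^\ab)_\tors$ is finite
(see~\cite[\S4]{Silverman}), so $D(P)$ may be replaced by $[K(P):K]$ in
Theorem~\ref{thm:main}.
\end{remark}

\begin{remark}
We expect that $\hhat(P)\gg\log D(P)$, but we have not been able to
prove this. Little more can be true. On $y^2=x(x^2+x+1)$, take points
whose $x$-coordinates are the first $r$ sufficiently large primes
$p\equiv2\pmod 3$. They lie in the eigenspaces of independent quadratic
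characters, so their sum has $D=2^r$ and height
$O(\log D\log\log D)$. We have also not removed $s$ from
Theorem~\ref{thm:uniform}. To do so would give an absolute lower bound
for nontorsion points of elliptic curves over $\QQ$, which is an open
case of Lang's height conjecture.
\end{remark}

Section~\ref{sec:history} reviews earlier work, and
Section~\ref{sec:prelim} contains notation and the standard congruences.
In Section~\ref{sec:torsion} we dispose of torsion points without using
the image of Galois. The earlier proofs extract from a congruence at one
prime a small contribution to the height. The purpose of
Sections~\ref{sec:liouville} and~\ref{sec:hodge} is to make the
contributions of many primes add up. We place a tuple of conjugates of
$P$ on a variety on which it behaves like a generic point, and there we
apply the arithmetic Hodge index theorem. The resulting inequality is
used for unramified primes in Section~\ref{sec:unram} and for ramified
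primes in Section~\ref{sec:ram}. Theorems~\ref{thm:main}
and~\ref{thm:unram} are proved in Section~\ref{sec:proof}.
Theorem~\ref{thm:uniform} is proved in Section~\ref{sec:uniform}, which
relies only on Sections~\ref{sec:prelim} and~\ref{sec:torsion}.

\section{Earlier Results on Heights in Abelian Extensions}
\label{sec:history}

\subsection{The Multiplicative Group}
Amoroso and Dvornicich~\cite{AD} found a positive lower bound for the
nonzero values of the Weil height on $\QQ^\ab$. Amoroso and
Zannier~\cite{AZ} obtained one on $K^\ab$ that depends only on
$[K:\QQ]$; see also~\cite{ADZ}. Theorem~\ref{thm:uniform} is an
elliptic analog of the latter result. Theorem~\ref{thm:main} has no
multiplicative analog, because $h(1+\zeta)\le\log2$ for every root of
unity $\zeta$.

\subsection{Elliptic Curves and Abelian Varieties}
Table~\ref{table:history} lists lower bounds for nontorsion points over
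$K^\ab$. There $d=[K:\QQ]$, and $c>0$ depends on the variety and on
$K$. The closest predecessor of Theorem~\ref{thm:uniform} is Jenvrin's
bound, which is fully explicit but requires complex multiplication.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|}\hline
$\hhat(P)\ge{}$ & Variety & Reference\\ \hline\hline
$c$ & $E$ with CM or $j$ nonintegral & Baker \cite{Baker}\\ \hline
$c$ & any $E$ & Silverman \cite{Silverman}\\ \hline
$c$ & any $A$ & Baker--Silverman \cite{BakerSilverman}\\ \hline
$2^{-4(9+h(j))d^2-32d-8}$ & $E$ with CM & Jenvrin \cite{Jenvrin}\\ \hline
$(s+2)^{-Cd}$ & any $E$ & Theorem \ref{thm:uniform}\\ \hline
$c(\log\log\log16D)^{1-\epsilon}$ & any $A$ & Theorem \ref{thm:main}\\ \hline
\end{tabular}
\medskip
\caption{Lower bounds for $\hhat$ over $K^\ab$}
\label{table:history}
\end{table}

Other extensions enlarge the field or the class of heights.
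Ratazzi~\cite{Ratazzi} bounds the height on a CM elliptic curve in
terms of the degree over $K^\ab$, Habegger~\cite{Habegger} treats
$\QQ(E_\tors)$ for $E/\QQ$, and Ferraguti and Pagano~\cite{FP} treat
dynamical canonical heights over $K^\ab$. For points over $K^\ab$,
these results give constant lower bounds.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation}
Throughout, $d=[K:\QQ]$, $g=\dim A$, and $G=\Gal(K^\ab/K)$. For a place
$w$ of a number field $L$, the absolute value $|\cdot|_w$ extends the
usual one on $\QQ$, and $n_w=[L_w:\QQ_w]/[L:\QQ]$. For a prime $\gp$ of
$K$ we use the following notation, dropping the subscript when
convenient. The last four items presuppose good reduction.

\begin{list}{}{\setlength{\labelwidth}{3em}\setlength{\leftmargin}{4em}}
\item[$q_\gp$] the norm of $\gp$.
\item[$\gamma_\gp$] the weight $(\log q_\gp)/q_\gp$. We put
  $\Gamma(S)=\sum_{\gp\in S}\gamma_\gp$.
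\item[$G_\gp^i$] the $i$th ramification group of $G$ at $\gp$ in the
  upper numbering.
\item[$\sigma_\gp$] a Frobenius element at $\gp$ in $G$.
\item[$A_\gp$] the reduction of $A$, an abelian variety over $\FF_q$.
\item[$F_\gp$] its Frobenius endomorphism.
\item[$\Phi_\gp$] the characteristic polynomial of $F_\gp$. Its roots
  have absolute value $\sqrt q$.
\item[$\tilde Q$] the image of $Q\in A(\bar K)$ in
  $A_\gp(\bar\ZZ/\gp\bar\ZZ)$, where $\bar\ZZ$ is the ring of all
  algebraic integers.
\end{list}

Note that $\tilde Q$ records the reduction of $Q$ at all places above
$\gp$ at once. We recall the estimates of Mertens and Chebyshev,
$$
  \sum_{q_\gp\le X}\gamma_\gp=\log X+O(1),\qquad
  \sum_{q_\gp\le X}\log q_\gp\ll X.
$$

Passing to a power of $\Lcal$, we assume that $\Lcal=\Ocal(1)$ for a
projective embedding of $A$, and we let $\Acal$ be the closure of $A$
in projective space over $\Ocal_K$. Write $\bar\Lcal$ for $\Lcal$,
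rigidified at the origin, with its canonical adelic metric. It is
nef~\cite{Zhang}. Call $\gp$ \emph{good} if $\Acal$ is an abelian
scheme at $\gp$ and the canonical metric at $\gp$ is the one given by
$\Ocal_\Acal(1)$. Almost all primes are good. Implied constants, and
the constants $c_1,c_2,\ldots\ge1$, depend only on $A/K$ and $\Lcal$
unless we say otherwise.

\subsection{Characters}
For $P\in A(K^\ab)$, let $\Xi(P)$ be the finite set of characters
$\chi$ of $G$ for which $P\otimes1\in A(K^\ab)\otimes\CC$ has nonzero
$\chi$-component. Then, for $\theta\in\ZZ[G]$,
\begin{equation}\label{eq:support}
  D(P)=|\langle\Xi(P)\rangle|,\qquad
  \Xi(\theta P)=\{\chi\in\Xi(P):\chi(\theta)\ne0\}.
\end{equation}
The height extends to a positive definite $G$-invariant Hermitian form
on $A(K^\ab)\otimes\CC$, so distinct components are orthogonal.

\subsection{Congruences}

\begin{definition}
An element $\tau\in G$ is \emph{$\gp$-deep} for $Q\in A(K^\ab)$ if
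there is an integer $i\ge0$ such that $\tau\in G_\gp^i$ and
$G_\gp^{i+1}$ fixes $Q$. It is then $\gp$-deep for every point of
$\ZZ[G]Q$.
\end{definition}

Part (b) of the next lemma is the congruence of Amoroso and Dvornicich,
in the form given in~\cite[Proposition 2.3]{AZ}.

\begin{lemma}\label{lem:cong}
Let $\gp$ be a prime of good reduction and let $Q\in A(K^\ab)$.
\begin{itemize}
\item[(a)] If $\gp$ is unramified in $K(Q)$, then
$\widetilde{\sigma_\gp Q}=F\tilde Q$. Hence $\Phi_\gp(\sigma_\gp)Q$
reduces to $0$.
\item[(b)] If $\tau$ is $\gp$-deep for $Q$, then $\tau$ has order at
most $q$ on $K(Q)$, and $F\widetilde{\tau Q}=F\tilde Q$. Hence
$q(1-\tau)Q$ reduces to $0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $L=K(Q)$. The endomorphism $F$ acts on $A_\gp(\Ocal_L/\gp\Ocal_L)$
through the $q$th power map of $\Ocal_L/\gp\Ocal_L$, and
$\Phi_\gp(F)=0$. This proves~(a).

For (b), let $I^i$ be the image of $G^i_\gp$ in $\Gal(L/K)$, and let
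$e=|I^0|$. Since $I^{i+1}=1$, local class field theory gives
$|I^i|\le q$. Let $l$ be the lower index corresponding to the upper
index $i$. If $i\ge1$, the Hasse--Arf theorem gives
$l\ge[I^0:I^i]\ge e/q$. If $i=0$, then $e\le q$. In both cases
$(l+1)q\ge e$. For $\alpha\in\Ocal_L$ we have
$\tau\alpha-\alpha\in\mathfrak P^{l+1}$ for all $\mathfrak P\mid\gp$,
so $(\tau\alpha)^q\equiv\alpha^q\pmod{\gp\Ocal_L}$. This gives
$F\widetilde{\tau Q}=F\tilde Q$. Finally, $[q]$ factors through $F$.
\end{proof}

\section{Removing the Torsion Points}
\label{sec:torsion}

Fix primes $\gp_0,\gp_1$ of good reduction with different residue
characteristics. Except in Section~\ref{sec:uniform}, we take them to
be good. Put
$$
  \Psi=\Phi_{\gp_0}(\sigma_{\gp_0})\Phi_{\gp_1}(\sigma_{\gp_1}),\quad
  \Lambda=\Psi A(K^\ab),\quad
  \Lambda_0=\{Q\in\Lambda:\tilde Q=0\text{ at }\gp_0\}.
$$
Both $\Lambda$ and $\Lambda_0$ are $\ZZ[G]$-modules. The operator
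$\Phi_\gp(\sigma_\gp)$ is the one used by Silverman, and the idea of
killing torsion by an element of the group ring appears
in~\cite{ADZ,Jenvrin}.

\begin{lemma}\label{lem:torsion}
The group $\Lambda$ is torsion free, so $D(Q)=[K(Q):K]$ for
$Q\in\Lambda$. For every prime $\gp$ of good reduction and every
$P\in A(K^\ab)$,
$$
  \Xi(\Phi_\gp(\sigma_\gp)P)=\Xi(P),\qquad
  \hhat(\Phi_\gp(\sigma_\gp)P)\le(1+\sqrt q)^{4g}\,\hhat(P).
$$
\end{lemma}

\begin{proof}
No root of $\Phi_\gp$ is a root of unity, and the absolute values of
its coefficients have sum at most $(1+\sqrt q)^{2g}$. This gives the
two displayed statements. Torsion of order prime to $q$ injects into
the reduction, so it is killed by $\Phi_\gp(\sigma_\gp)$. Hence $\Psi$
kills $A(K^\ab)_\tors$. If $\Psi P$ is torsion, then
$\Xi(P)=\Xi(\Psi P)$ is empty. So $P$ is torsion, and $\Psi P=0$.
\end{proof}

\section{A Liouville Inequality on an Auxiliary Variety}
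\label{sec:liouville}

The product formula says nothing about a function that vanishes at the
point under study. We now attach to an algebraic point a variety on
which an approximate product formula holds for every nonzero function.
Implied constants in this section are absolute. For a tuple $x$, we
write $|x|_w=\max|x_i|_w$ and $h(x)=\sum n_w\log^+|x|_w$.

\begin{proposition}\label{prop:liouville}
Let $L$ be a number field, let $x\in L^n$, let $b$ be a positive
integer, and let $U\ge\max\{n+1,h(x),\log b\}$. There is a
$\QQ$-irreducible variety $Z\subset\mathbb A^n$ having $x$ as a smooth
point, with the following properties.
\begin{itemize}
\item[(a)] $Z$ has at most $\exp O(n^2(n+\log U))$ geometric
components.
\item[(b)] Every polynomial over $\QQ$ of degree at most $U$ that
vanishes at $x$ vanishes on $Z$.
\item[(c)] Let $Z^\circ$ be the geometric component through $x$, and
for each place $w$ of $L$ put
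$$
  B_w=\{z\in Z^\circ(\CC_w):|z-x|_w\le\min(1,|b|_w)\}.
$$
Let $f\in\QQ(Z)^*$, let $N\ge0$ be an integer, and let $m_w$ be real
numbers, almost all zero. Suppose that, away from a proper closed
subset of $Z$, the function $|f(z)|/\max(1,|z|)^N$ is bounded on
$Z(\CC)$, and $\log|f|_w\le m_w$ on $B_w$ for all $w$. Then
$\sum_w n_wm_w\ge-N$.
\end{itemize}
\end{proposition}

We need three facts about the multiplier ideal $\Jcal(\Dcal)$ of an
effective $\QQ$-divisor on a smooth complex variety; see
\cite[\S\S9.4--9.5]{Lazarsfeld}.
\begin{itemize}
\item[(M1)] (Restriction) If $H$ is a smooth hypersurface not contained
in the support of $\Dcal$ and $0<\eta<1$, then
$\Jcal(H,\Dcal|_H)\subset\Jcal(\Dcal+(1-\eta)H)\,\Ocal_H$.
\item[(M2)] (Subadditivity)
$\Jcal(\Dcal+\Dcal')\subset\Jcal(\Dcal)\Jcal(\Dcal')$.
\item[(M3)] (Global generation) On $\PP^n$, the sheaf
$\Jcal(\Dcal)\otimes\Ocal(\lfloor\deg\Dcal\rfloor)$ is generated by its
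global sections.
\end{itemize}
Their use in Step 3 below follows the method of Bombieri, Skoda,
Waldschmidt, and Esnault--Viehweg for singular hypersurfaces;
see~\cite[\S10.1]{Lazarsfeld}.

\begin{proof}
\emph{Step 1. The equations.}
Let $I_\Delta$ be the space of polynomials in $\QQ[X_1,\ldots,X_n]$ of
degree at most $\Delta$ that vanish at $x$. Let $e(\Delta)$ be its
codimension among all polynomials of degree at most $\Delta$, and let
$r(\Delta)$ be the rank over $L$ of $\{dp(x):p\in I_\Delta\}$. The
standard monomials of the ideal of $x$, for a graded monomial order,
form a set closed under taking divisors. Halving exponents and rounding
down therefore shows that $e(2\Delta)\le2^ne(\Delta)$.

Put $M=\lceil C_0n^22^nU\rceil$, with $C_0$ a large absolute constant.
The function $r(\Delta)$ is nondecreasing and at most $n$, so some
$\Delta\in\{1,M,\ldots,M^n\}$ satisfies $r(\Delta)=r(M\Delta)$. Call
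this common value $r$.

The orthogonal complement of $I_{2\Delta}$ is spanned by $e(2\Delta)$
conjugates of the vector of monomials in $x$. Hence the lattice of
integral polynomials in $I_{2\Delta}$ has logarithmic covolume at most
$3\Delta Ue(2\Delta)$. By the theorem of Bombieri and
Vaaler~\cite{BV}, the space $I_{2\Delta}$ has a basis of integral
polynomials $p$ with
$$
  \sum_p\log|p|_\infty\le3\Delta Ue(2\Delta),
$$
where $|p|_\infty$ is the largest absolute value of a coefficient.

Suppose that $f_1,\ldots,f_i$ have been chosen from this basis, with
$i<r$. Let $I'\subset I_{2\Delta}$ consist of the polynomials whose
differential at $x$ lies in the $L$-span of
$df_1(x),\ldots,df_i(x)$. There is some $p\in I_\Delta$ outside $I'$.
For $\deg p'\le\Delta$, we have $pp'\in I'$ only if $p'(x)=0$. Thus
$I'$ has codimension at least $e(\Delta)$ in $I_{2\Delta}$, and at
least $e(\Delta)$ basis vectors lie outside it. Let $f_{i+1}$ be the
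smallest of them. In this way we obtain $f_1,\ldots,f_r\in I_{2\Delta}$
with independent differentials at $x$ and with
$$
  \log|f_i|_\infty\le3\cdot2^n\Delta U.
$$
Let $Z$ be the $\QQ$-component of $\{f_1=\cdots=f_r=0\}$ through $x$.
It is smooth at $x$, of dimension $m=n-r$. By B\'ezout's theorem it has
at most $(2\Delta)^n$ geometric components, which proves (a).

\emph{Step 2. A parametrization.}
Write $X=x+(y,t)$, with $r$ coordinates $y$ and $m$ coordinates $t$,
chosen so that $J=(\partial f_i/\partial y_l)(x)$ is invertible. Measure
a family of coefficients by the maximum of their absolute values if $w$
is finite, and by the sum if $w$ is infinite. Let $\kappa_w\ge1$ be the
size of the coefficients of the system $J^{-1}(f_i(x+(y,t)))_i$, with
$\kappa_w=1$ if $r=0$. Put $\varrho_w=\min(1,|b|_w)/\kappa_w$. Each
coefficient of the system is an $r\times r$ determinant in the Taylor
coefficients of the $f_i$ at $x$, divided by $\det J$. So the product
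formula gives
\begin{equation}\label{eq:radius}
  \sum_w n_w\log\varrho_w^{-2}\le\rho:=C_1n2^n\Delta U,
\end{equation}
where $C_1\ge1$ is absolute and independent of $C_0$.

Substitute $y=\varrho_wy'$ and $t=\varrho_w^2t'$. The system becomes
$y'=\phi(y',t')$, where $\phi$ has size at most $1$, has no constant
term, and has no term linear in $y'$ alone. Solving by iteration, we
see that its formal solution has size at most $1$. Hence the power
series $y(t)\in L[[t]]^r$ that parametrize $Z$ at $x$ converge for
$|t|_w<\varrho_w^2$ and map this polydisc into $B_w$.

\emph{Step 3. A multiplicity estimate.}
We claim that
\begin{equation}\label{eq:mult}
  \ord_x(p|_Z)\le(\deg p)/\rho
  \qquad\text{for all $p\in\QQ[X]$ with $p|_Z\ne0$.}
\end{equation}
Since $\rho>U$, this will prove (b). Let $\mu=\ord_x(p|_Z)$. We may
assume that $\mu\ge1$, and then $m\ge1$. On $\PP^n$ consider
$$
  \Dcal=\Bigl(1-\frac1{2n\mu}\Bigr)\sum_{i=1}^r\divi f_i
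        +\frac{m+1}{\mu}\divi p,
$$
where $\divi$ denotes the closure of the affine divisor.

The monomial valuation at $x$ with weight $\mu$ on each $f_i$ and
weight $1$ on each $t_l$ has log discrepancy $r\mu+m$, and its value on
$\Dcal$ is at least this large. So every element of $\Jcal(\Dcal)$
vanishes at $x$. On the other hand, $r$ applications of (M1) near $x$
show that $\Jcal(\Dcal)\Ocal_Z$ contains
$\Jcal'=\Jcal(Z,\frac{m+1}\mu\divi p|_Z)$. By (M2) we have
$p^{m+1}\in(\Jcal')^\mu$, so $\Jcal'$ has order at most $m+1$ at $x$.
As $\Jcal(\Dcal)$ is defined over $\QQ$, (M3) provides $p'\in\QQ[X]$
with
$$
  \deg p'\le2r\Delta+(m+1)(\deg p)/\mu,\qquad
  1\le\ord_x(p'|_Z)\le m+1.
$$

The operator
$p'\mapsto\det\bigl(\partial(f_1,\ldots,f_r,p')/\partial(y,t_l)\bigr)$
is defined over $\QQ$ and raises degrees by at most $2r\Delta$. On $Z$
near $x$ it acts as a unit times $\partial/\partial t_l$. Applying at
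most $m$ such operators, we reach a polynomial whose restriction to $Z$
has order exactly $1$ at $x$. Its differential is independent of the
$df_i(x)$, so its degree exceeds $M\Delta$. Therefore
$$
  2(m+1)r\Delta+(m+1)(\deg p)/\mu>M\Delta,
$$
and \eqref{eq:mult} follows if $C_0$ is large enough.

\emph{Step 4. Proof of \textup{(c)}.}
The growth condition makes $f$ a regular section of $\Ocal(N)$ on the
normalization of the projective closure of $Z$. Such a section is
integral over the homogeneous coordinate ring. Using a nonzero
homogeneous element of the conductor, we find $N_0$ and polynomials
$p_l\in\QQ[X]$, for all $l\ge0$, such that
$$
  p_l|_Z=p_0f^l\ne0,\qquad\deg p_l\le lN+N_0.
$$
Expand $p_l$ as a power series in $t$. By \eqref{eq:mult}, some monomial
of degree at most $(lN+N_0)/\rho$ has a nonzero coefficient. Bound this
coefficient by Cauchy's inequality on the polydiscs of Step 2, and apply
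the product formula and \eqref{eq:radius}. We obtain
$$
  0\le C(p_0)+l\sum_wn_wm_w+lN+N_0,
$$
where $C(p_0)$ is independent of $l$. Now let $l\to\infty$.
\end{proof}

\section{Adding the Contributions of Different Primes}
\label{sec:hodge}

\subsection{The Basic Inequality}
Let $R=\End_K(A)$, and for good $\gp$ let
$R_\gp=\End(A_\gp)\supset R$. We identify $R^k$ with the group of
homomorphisms $A^k\to A$, and write $\pi_1$ for the first projection.
Fix a $\ZZ$-basis of $R$ containing $1$. It gives coordinates on
$R^k\otimes\RR$.

Let $\mathcal C$ be an effective $1$-cycle with rational coefficients on
$A^k$, defined over $K$, and let $\mathcal C_\gp$ be its specialization.
Put
$$
  \delta(\theta)=\deg(\theta^*\Lcal\cdot\mathcal C)\quad(\theta\in R^k),
  \qquad
  \delta_\gp(\xi)=\deg(\xi^*\Lcal\cdot\mathcal C_\gp)\quad(\xi\in R_\gp^k).
$$
These are positive semidefinite quadratic forms. We extend them to real
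coefficients and use the same letters for the bilinear forms. The form
$\delta_\gp$ extends $\delta$, and
$\delta_\gp(F\xi)=q\,\delta_\gp(\xi)$.

A \emph{relation} at $\gp$ for $\bfP\in A(\bar K)^k$ is an element
$u\in R_\gp^k$ with $u(\tilde\bfP)=0$.

\begin{theorem}\label{thm:key}
There is a constant $c_1$ with the following property. Let $T\ge2$, and
let $\bfP=(P_1,\ldots,P_k)\in A(\bar K)^k$ satisfy
$$
  k\le T,\qquad\hhat(P_i)\le T,\qquad[K(P_1):K]>\exp(c_1T^6).
$$
Let $\Ucal$ be a finite set of relations for $\bfP$ at good primes of
norm at most $T$. Then there is a cycle $\mathcal C$ as above, with
$\delta(\pi_1)>0$, such that
\begin{equation}\label{eq:key}
  \sum_\gp t_\gp(\log q_\gp)
     \bigl(4\delta_\gp(\theta,\xi_\gp)-3\delta_\gp(\xi_\gp)\bigr)
  \le2d\,\delta(\theta)\Bigl(\hhat(\theta\bfP)+\frac1T\Bigr).
\end{equation}
Here $\theta\in R^k\otimes\RR$ is any element with coordinates in
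$[-1,1]$, the sum is over any family of relations $u_\gp\in\Ucal$ at
distinct primes, and
$$
  \xi_\gp=s_\gp F_\gp^{-i_\gp}u_\gp,\qquad
  t_\gp=s_\gp^2q_\gp^{-i_\gp}
$$
for any $s_\gp\in[0,1]$ and $i_\gp\in\{0,1\}$.
\end{theorem}

Since \eqref{eq:key} is linear in $\mathcal C$, we may normalize
$\delta(\pi_1)=1$. Suppose that $\pi_1$ belongs to $\Ucal$ as a relation
at $\gp_0$. Using this relation alone, with $\xi=\pi_1/2$, we find that
\begin{equation}\label{eq:gap}
  \delta(\theta,\pi_1)\ge\tfrac12\quad\Longrightarrow\quad
  \delta(\theta)\Bigl(\hhat(\theta\bfP)+\frac1T\Bigr)
  \ge\frac{\log2}{32d}>\frac1{50d}.
\end{equation}
This is a height gap that applies to real linear combinations of points.

\subsection{Two Results from Arakelov Theory}
Let $\Ycal$ be a normal projective arithmetic variety whose generic
fiber has dimension $m\ge1$. Green functions are taken to be of
continuous type. Let $\one$ be the arithmetic divisor with trivial
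finite part and constant Green function that gives every point height
$1$.

\begin{itemize}
\item[(A1)] The arithmetic volume $\avol$ is continuous and homogeneous
of degree $m+1$ on any finite dimensional space of arithmetic
$\RR$-divisors. At a big divisor it is differentiable in every direction
$\bar X$. The derivative is $(m+1)\lim_l\bar H_l^m\cdot\bar X$, where
the $\bar H_l$ are nef arithmetic $\RR$-divisors on birational models of
$\Ycal$ that do not depend on $\bar X$. This is Chen's
theorem~\cite{Chen}, as extended in~\cite[Theorem~5.3]{Ikoma}
and~\cite[Theorem~5.4]{BallaySombra}.
\item[(A2)] Let $\bar H$ be a nef adelic $\QQ$-line bundle with big
generic fiber, and let $\bar X$ be a real linear combination of
integrable adelic line bundles. If
$\one\cdot\bar X\cdot\bar H^{m-1}=0$, then
$\bar X^2\cdot\bar H^{m-1}\le0$. This is the Hodge index theorem of Yuan
and Zhang~\cite[Theorem~1.3]{YZ}, extended to real coefficients by
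continuity.
\end{itemize}

In Step 2 below we represent a height by an intersection product, by
maximizing a volume. This device comes from the theory of globally
valued fields of Ben Yaacov and Hrushovski, and its arithmetic form is
due to Szachniewicz~\cite{Szachniewicz}.

\begin{proof}[Proof of Theorem~\ref{thm:key}]
\emph{Step 1. The variety.}
Let $\Theta\subset R^k$ consist of the basis vectors and their pairwise
sums. Let $\nu=\lceil cT^2\rceil$, with $c$ a large constant. Form a
tuple $x$ from a fixed primitive element $\alpha$ of $K$, from affine
coordinates of the $P_i$, and from affine coordinates $x_a$ of the
points $\nu a\bfP$ for $a\in\Theta$. For each point we use a standard
chart that contains it. Then $x$ has $O(T^2)$ entries and height at most
$T^{O(1)}$.

The conditions that $P_i$ lie on $A$ and that $x_a$ represent
$\nu a\bfP$ each involve at most three points. Each defines a variety of
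degree at most $T^{O(1)}$, so it is cut out set-theoretically by
equations of that degree. Writing their coefficients as polynomials in
$\alpha$, and adding the minimal polynomial of $\alpha$, we get
equations over $\QQ$.

Apply Proposition~\ref{prop:liouville} with $b$ the product of the
rational primes up to $T$ and with a suitable $U=T^{O(1)}$. By (b), $Z$
is a $K$-variety, locally closed in $A^k$, and the coordinates $z_a$ on
$Z$ describe the map $\nu a$. By (a), $Z$ has at most $\exp(c_1T^6)$
geometric components for a suitable $c_1$. Since $P_1$ has more
conjugates than this, $\pi_1$ is not constant on $Z^\circ$. In
particular $m=\dim Z\ge1$.

Choose a normal projective arithmetic variety $\Ycal\to\Acal^k$ with
function field $\QQ(Z)$ on which every $\nu a$ extends to a morphism to
$\Acal$. We also require that, for each $u\in\Ucal$, the subscheme
$\ker u\subset A_\gp^k\subset\Acal^k$ pull back to a Cartier divisor
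$E_u$. Put
$$
  V_u=\Ycal_\gp-E_u,
$$
where $\Ycal_\gp$ is the fiber above $\gp$. Both $E_u$ and $V_u$ are
effective. Let $\bar D_a$ be the pullback by $\nu a$ of the hyperplane
at infinity of the chosen chart, with local heights $\log^+|z_a|_w$.

\emph{Step 2. The polarization.}
For a real vector $\beta$, put
\begin{gather*}
  \bar B(\beta)=\sum_a\beta_a\bar D_a+\sum_u\beta_u\nu^2V_u+\beta_0\one,\\
  \ell(\beta)=\sum_a\beta_ah(x_a)+\beta_0,\qquad
  \|\beta\|=\sum_a|\beta_a|+\sum_u|\beta_u|.
\end{gather*}
The $\beta$ for which $\bar B(\beta)$ is big form an open cone. It is
nonempty, because $\sum\bar D_a$ is nef with big generic fiber and so
$\sum\bar D_a+\one$ is big. We claim that on this cone
\begin{equation}\label{eq:bigcone}
  \ell(\beta)\ge-2\|\beta\|.
\end{equation}

By density and homogeneity, we may assume that $\beta$ is integral and
that $\bar B(\beta)$ has a nonzero section $f$ of supremum norm at most
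$1$. Then $\log|f|_w$ is at most the local height attached to
$\bar B(\beta)$. If $w\mid\gp$ and $u$ is a relation at $\gp$, every
point of $B_w$ is congruent to $\bfP$ modulo $\gp$, so its reduction
lies in $\ker u$. Hence the local height of $V_u$ vanishes on $B_w$.
Moreover, on $B_w$ the function $\log^+|z_a|_w$ equals $\log^+|x_a|_w$
if $w$ is finite, and differs from it by at most $\log2$ if $w$ is
infinite. So Proposition~\ref{prop:liouville}(c) applies with
$N=\|\beta\|$ and $\sum n_wm_w=\ell(\beta)+\|\beta\|\log2$. This proves
\eqref{eq:bigcone}.

The function $\ell^+=\ell+3\|\cdot\|$ is sublinear. By
\eqref{eq:bigcone} it is positive on the cone, and the part of the cone
where $\ell^+\le1$ is bounded. Hence
$\avol(\bar B(\beta))^{1/(m+1)}/\ell^+(\beta)$ attains a positive
maximum $\kappa$ at some $\beta^*$ in the cone. For every $\beta$ and
small $t>0$,
$$
  \avol(\bar B(\beta^*+t\beta))^{1/(m+1)}
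  \le\avol(\bar B(\beta^*))^{1/(m+1)}+t\kappa\,\ell^+(\beta).
$$
Thus a positive multiple of the derivative of $\avol$ at $\beta^*$ is a
linear form bounded above by $\ell^+$. Such a form takes the value $1$
on $\one$, and is within $3$ of $\ell$ on each of the other generators.

By (A1), after replacing $\Ycal$ by a higher model, there is a nef
$\bar H$ for which
$\lambda(\bar X)=(\bar X\cdot\bar H^m)/(\one\cdot\bar H^m)$ satisfies
\begin{equation}\label{eq:approx}
  |\lambda(\bar D_a)-h(x_a)|<4,\qquad|\lambda(V_u)|<4\nu^{-2}.
\end{equation}
Adding a small ample divisor, we may assume that $\bar H$ is a
$\QQ$-divisor with ample generic fiber $H$. Let $\mathcal C$ be the
image in $A^k$ of an effective cycle representing
$H^{m-1}/\deg_K(H^m)$. Since $\pi_1$ is not constant on $Z^\circ$, we
have $\delta(\pi_1)>0$. Put
$$
  \langle\bar X,\bar X'\rangle
   =(\bar X\cdot\bar X'\cdot\bar H^{m-1})/(\one\cdot\bar H^m).
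$$

\emph{Step 3. The canonical metrics.}
Write $\theta\otimes\theta=\sum_{a\in\Theta}\theta_a\,a\otimes a$, with
$\sum|\theta_a|\ll T^2$, and put
$\bar L_\theta=\sum\theta_a\,a^*\bar\Lcal$. For integral $\theta$ this
is $\theta^*\bar\Lcal$, by the theorem of the cube, and so it is nef.
By homogeneity and continuity, for all $\theta$,
$$
  \langle\bar L_\theta,\bar L_\theta\rangle\ge0,\qquad
  \langle\one,\bar L_\theta\rangle=\delta(\theta).
$$
The metrics of $\nu^2a^*\bar\Lcal=(\nu a)^*\bar\Lcal$ and of $\bar D_a$
differ by bounded amounts at a fixed finite set of places. As $\bar H$
is nef, \eqref{eq:approx} gives
$\lambda(a^*\bar\Lcal)=\hhat(a\bfP)+O(\nu^{-2})$. There are at most $dT$
primes of norm at most $T$. So if $c$ is large enough,
\begin{equation}\label{eq:lambda}
  \lambda\Bigl(\bar L_\theta+\sum_\gp t_\gp V_{u_\gp}\Bigr)
  \le\hhat(\theta\bfP)+\frac1T.
\end{equation}

\emph{Step 4. The local terms.}
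Fix $\gp$, and write $u$, $\xi$, $t$, $V$, $E$ for the objects attached
to it. Intersecting $\bar H^{m-1}/\deg_K(H^m)$ with $V$ and with $E$,
and pushing forward to $A_\gp^k$, splits $\delta_\gp$ into a sum
$\delta_V+\delta_E$ of positive semidefinite forms. Each of them is
multiplied by $q$ under $F$. Since $E$ maps into $\ker u$, we have
$\delta_E(u)=0$, and hence $\delta_E(\xi)=0$. Thus $\xi$ lies in the
kernel of $\delta_E$, and the inequality $\delta_V(\theta-\xi)\ge0$
yields
$$
  \langle\bar L_\theta,V\rangle=\frac{\log q}{d}\,\delta_V(\theta)
  \ge\frac{\log q}{d}\bigl(2\delta_\gp(\theta,\xi)-\delta_\gp(\xi)\bigr).
$$

Next let $\mathfrak m$ be the ideal sheaf of the origin in $A_\gp$. The
sheaf $\Ocal(-E)|_V=\Ocal(-E)/\Ocal(-\Ycal_\gp)$ is a quotient of
$u^*\mathfrak m$, and $\Lcal\otimes\mathfrak m$ is globally generated.
So $u^*\Lcal\otimes\Ocal(-E)$ is nef on $V$. Since $\Ocal(\Ycal_\gp)$ is
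trivial on $V$,
$$
  \langle V,V\rangle=-\langle E,V\rangle
  \ge-\frac{\log q}{d}\,\delta_\gp(u).
$$
As $t\,\delta_\gp(u)=\delta_\gp(\xi)$, we conclude that
\begin{equation}\label{eq:local}
  2t\langle\bar L_\theta,V\rangle+t^2\langle V,V\rangle
  \ge\frac{t\log q}{d}\bigl(4\delta_\gp(\theta,\xi)-3\delta_\gp(\xi)\bigr).
\end{equation}

\emph{Step 5. The Hodge index theorem.}
The class
$$
  \bar X=\bar L_\theta+\sum_\gp t_\gp V_{u_\gp}-\delta(\theta)\bar H
$$
satisfies $\langle\one,\bar X\rangle=0$, so
$\langle\bar X,\bar X\rangle\le0$ by (A2). Divisors above different
primes are orthogonal. Expanding, and discarding the nonnegative terms
$\langle\bar L_\theta,\bar L_\theta\rangle$ and
$\delta(\theta)^2\langle\bar H,\bar H\rangle$, we get
$$
  \sum_\gp\bigl(2t_\gp\langle\bar L_\theta,V_{u_\gp}\rangle
      +t_\gp^2\langle V_{u_\gp},V_{u_\gp}\rangle\bigr)
  \le2\delta(\theta)\,
     \lambda\Bigl(\bar L_\theta+\sum_\gp t_\gp V_{u_\gp}\Bigr).
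$$
Together with \eqref{eq:lambda} and \eqref{eq:local}, this is
\eqref{eq:key}.
\end{proof}

\section{The Unramified Case}
\label{sec:unram}

In general Frobenius does not lift to an endomorphism of $A$. However,
a cycle coming from characteristic $0$ sees only its projection to
$R\otimes\RR$.

\begin{lemma}\label{lem:projection}
For each good $\gp$ there is an element $a\in R\otimes\RR$, with
coordinates $O(q^{-1/2})$, such that
$\delta_\gp(x,F^{-1}y)=\delta(x,ay)$ for all $x,y\in R^k$ and all cycles
$\mathcal C$ as above.
\end{lemma}

\begin{proof}
Give $R_\gp\otimes\RR$ the Euclidean structure
$\Tr(\phi\psi^\dagger)$, where $\dagger$ is the Rosati involution of
$\Lcal$. Its restriction to $R\otimes\RR$ is independent of $\gp$. Let
$a$ be the orthogonal projection of $F^{-1}$ to $R\otimes\RR$. Since
$FF^\dagger=q$, we have $\Tr(aa^\dagger)\le2g/q$.

By linearity we may take $\mathcal C$ to be a curve. Let $J$ be the
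Jacobian of its normalization, and let $\psi\in R$ be the composite
$$
  A\longrightarrow A^\vee\xrightarrow{\ x^*\ }J\xrightarrow{\ y_*\ }A,
$$
whose first map is the polarization. The $H_1\otimes H_1$ component of
the $\ell$-adic class of $(x,y)_*\mathcal C$ is, up to sign, the
homomorphism $y_*x^*$. Cycle classes are compatible with
specialization. So for $\phi\in R_\gp$, pairing with the class of
$(x+\phi y)^*\Lcal-x^*\Lcal-(\phi y)^*\Lcal$ gives
$$
  2\delta_\gp(x,\phi y)=\pm\Tr(\phi\psi),
$$
with a fixed sign. As $\psi^\dagger\in R\otimes\QQ$, the right side
vanishes for $\phi=F^{-1}-a$.
\end{proof}

\begin{proposition}\label{prop:unram}
There is a constant $c_2$ with the following property. Let $X\ge2$, let
$Q\in\Lambda_0$ satisfy $\log D(Q)\ge c_2X^6$, and let $S$ be a set of
good primes of norm at most $X$ that are unramified in $K(Q)$. Then
$\Gamma(S)\ll\hhat(Q)+1$.
\end{proposition}

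\begin{proof}
Put $h=\hhat(Q)+1$, and let $c$ be a large constant. The primes with
$\log q\le ch$ have total weight $O(h)$, so we remove them from $S$. If
any prime remains, then $h\le\log X$.

Apply Theorem~\ref{thm:key} with $T=cX$ to
$\bfP=(Q,(\sigma_\gp Q)_{\gp\in S})$. Write $x=\pi_1$ and $y_\gp$ for the
projections. The relations are $x$ at $\gp_0$ and, by
Lemma~\ref{lem:cong}(a), $\pm(Fx-y_\gp)$ at $\gp\in S$. Normalize
$\delta(x)=1$. Fix $\gp\in S$, and put $y=y_\gp$ and $z=F^{-1}y$.

We first show that $\delta_\gp(z)<4$. Otherwise
$\delta_\gp(Fx)\le\delta(y)/4$, so $u=y-Fx$ satisfies
$\delta_\gp(y,u)\ge\delta(y)/2$ and $\delta_\gp(u)\le9\delta(y)/4$. Take
$\theta=y$ and $\xi=u/8$ in \eqref{eq:key}. Then
$4\delta_\gp(y,\xi)-3\delta_\gp(\xi)\ge\delta(y)/8>0$, and we get
$\log q\le1024\,dh$. This is false for large $c$.

Next we show that $\delta_\gp(x,z)<1/2$. Otherwise
Lemma~\ref{lem:projection} shows that $\theta=ay$ satisfies
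$\delta(\theta,x)\ge1/2$. For each basis element $\phi$ of $R$, some
multiple of $\Lcal$ exceeds $\phi^*\Lcal$ by an ample class. Hence
$$
  \delta(\theta)\ll\delta(y)/q=\delta_\gp(z)<4,\qquad
  \hhat(\theta\bfP)\ll h/q.
$$
So \eqref{eq:gap} gives $1\ll h/q+1/T$, which is again false for large
$c$.

It follows that $\delta_\gp(x,x-z)\ge1/2$ and $\delta_\gp(x-z)\le9$.
Thus $\xi_\gp=(x-z)/16$ satisfies
$$
  4\delta_\gp(x,\xi_\gp)-3\delta_\gp(\xi_\gp)\ge\frac5{256},\qquad
  t_\gp\log q_\gp=\frac{\gamma_\gp}{256}.
$$
Now \eqref{eq:key}, with $\theta=x$ and all $\gp\in S$ together, gives
$\Gamma(S)\ll h$.
\end{proof}

\section{The Ramified Case}
\label{sec:ram}

\subsection{The Height Carried by Slightly Ramified Characters}
We show that a definite part of the height of a point of $\Lambda_0$
comes from characters that are close to $1$ on most deep elements.

\begin{proposition}\label{prop:ram}
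There is a constant $c_3$ with the following property. Let $j\ge1$, let
$X\ge2$, and let $Q\in\Lambda_0$ satisfy $\hhat(Q)\le X$ and
$D(Q)\ge\exp\exp(c_3jX)$. For $1\le i\le j$, let $S_i$ be a set of good
primes of norm at most $X$, let $\tau_{i,\gp}$ be $\gp$-deep for $Q$ for
each $\gp\in S_i$, and put
\begin{equation}\label{eq:omega}
  \omega_i(\chi)=\sum_{\gp\in S_i}\gamma_\gp|1-\chi(\tau_{i,\gp})|^2.
\end{equation}
Let $M\ge64dj(\hhat(Q)+1)$, and let $e_i$ be the projection onto the
components with $\omega_i(\chi)\le M$. Then
$$
  \hhat(e_1\cdots e_jQ)\ge\frac1{100d}.
$$
\end{proposition}

\begin{proof}
Let $G'\subset\Gal(K(Q)/K)$ be generated by the $\tau_{i,\gp}$. By
Lemma~\ref{lem:cong}(b) and Chebyshev's estimate, $|G'|\le T=\exp(cjX)$
for a constant $c$. We take $c$ so large that
$T\ge\max\{X,q_{\gp_0},100d\}$. Apply Theorem~\ref{thm:key} to
$\bfP=(\sigma Q)_{\sigma\in G'}$, identifying
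$\RR^k\subset R^k\otimes\RR$ with $\RR[G']$ and $\pi_1$ with $1$. For
each $\sigma\in G'$ we use the relation $\sigma$ at $\gp_0$ and the
relations $F(1-\tau_{i,\gp})\sigma$ at $\gp\in S_i$.

We need \eqref{eq:key} only when $\theta$ and the $\xi_\gp$ lie in
$\RR[G']$, where every $\delta_\gp$ equals $\delta$. The set of
relations is stable under $G'$, and
$\hhat(\sigma\theta Q)=\hhat(\theta Q)$. So these instances of
\eqref{eq:key} remain true when $\delta$ is replaced by its average
over $G'$. After this replacement and the normalization $\delta(1)=1$,
there is a probability measure $\mu$ on the characters of $G'$ with
$\delta(\theta)=\int|\chi(\theta)|^2\,d\mu$.

Fix $i$, and take $\theta=1$ and $\xi_\gp=(1-\tau_{i,\gp})/2$ for
$\gp\in S_i$. Then $t_\gp\log q_\gp=\gamma_\gp/4$ and
$$
  \delta(1,\xi_\gp)=\delta(\xi_\gp)
   =\frac14\int|1-\chi(\tau_{i,\gp})|^2\,d\mu.
$$
So \eqref{eq:key} gives $\int\omega_i\,d\mu\le32d(\hhat(Q)+1)$, and
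hence $\mu\{\omega_i>M\}\le1/(2j)$.

The projection $e=e_1\cdots e_j$ acts as an idempotent of $\RR[G']$,
whose coefficients lie in $[-1,1]$. We have just shown that
$\frac12\le\delta(e,1)=\delta(e)\le1$. Apply \eqref{eq:gap} with
$\theta=e$.
\end{proof}

\subsection{Keeping the Degree Large}
Applying $1-\tau$ can make the degree of a point collapse. The next
lemma prevents this at many primes simultaneously.

\begin{lemma}\label{lem:clean}
There is a constant $c_4$ with the following property. Let $S$ be a
nonempty finite set of primes, let $B\ge2$, and let $P\in\Lambda$
satisfy $\log D(P)\ge c_4|S|(\log B)^2$. Then there are $\sigma\in G$
and $S'\subset S$, with $\Gamma(S')\ge\Gamma(S)/3$, such that
$Q=(1-\sigma)P$ satisfies $D(Q)>B$ and, for each $\gp\in S'$, one of the
following holds:
\begin{itemize}
\item[(i)] $\gp$ is unramified in $K(Q)$;
\item[(ii)] some $\tau$ that is $\gp$-deep for $Q$ satisfies
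$D((1-\tau)Q)>B$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\Xi=\Xi(P)$. Given a subgroup $W\subset\langle\Xi\rangle$, let
$i_\gp\ge-1$ be the least integer such that every character in
$\Xi\smallsetminus W$ is trivial on $G_\gp^{i_\gp+1}$. If $i_\gp\ge0$,
let $\Xi_\gp$ consist of the characters in $\Xi\smallsetminus W$ that
are nontrivial on $G_\gp^{i_\gp}$. If $i_\gp=-1$, let
$\Xi_\gp=\Xi\smallsetminus W$.

Start with $W=1$. As long as some $\gp\in S$ has $i_\gp\ge0$ and
$|\langle\Xi_\gp\rangle|\le B^8$, adjoin $\Xi_\gp$ to $W$. This lowers
$i_\gp$ and raises none of the other indices. By Hensel's lemma and
local class field theory, a character of order $n$ is trivial on
$G_\gp^i$ for $i>2\ord_\gp(n)$. So a step at $\gp$ can occur only when
$i_\gp\le16d\log_2B$. The process therefore stops with
$\log|W|\ll|S|(\log B)^2$. If $c_4$ is large, then
$|\langle\Xi\smallsetminus W\rangle|\ge D(P)/|W|>B^8$. Thus at the end
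$|\langle\Xi_\gp\rangle|>B^8$ for every $\gp\in S$.

Suppose that a random subset $Y'$ of a finite set of characters
$Y=\{\chi_1,\chi_2,\ldots\}$ contains each element with probability at
least $1/2$. We always have
$$
  |\langle Y'\rangle|\ge\prod_{\chi_l\in Y'}
  [\langle\chi_1,\ldots,\chi_l\rangle:\langle\chi_1,\ldots,\chi_{l-1}\rangle].
$$
So $\log|\langle Y'\rangle|$ has mean at least
$\frac12\log|\langle Y\rangle|$. As it never exceeds
$\log|\langle Y\rangle|$, it is at least
$\frac14\log|\langle Y\rangle|$ with probability at least $1/3$.

When $i_\gp\ge0$, apply the statement about the mean to a uniformly
random element of $G_\gp^{i_\gp}$. We find $\tau_\gp\in G_\gp^{i_\gp}$
such that $\{\chi\in\Xi_\gp:\chi(\tau_\gp)\ne1\}$ generates a group of
order greater than $B^4$. Replace $\Xi_\gp$ by this subset.

Now choose $\sigma$ uniformly at random in the common kernel of the
characters in $W$. Let $S'$ be the set of $\gp$ for which
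$\{\chi\in\Xi_\gp:\chi(\sigma)\ne1\}$ generates a group of order greater
than $B$. Each $\gp$ lies in $S'$ with probability at least $1/3$, so
some $\sigma$ gives $\Gamma(S')\ge\Gamma(S)/3$. We have
$\Xi(Q)\subset\Xi\smallsetminus W$, and $\Lambda$ is torsion free, so
$G_\gp^{i_\gp+1}$ fixes $Q$. The assertions now follow
from~\eqref{eq:support}.
\end{proof}

\section{Proof of the Main Theorem}
\label{sec:proof}

\begin{lemma}\label{lem:start}
Let $B\ge2$, and let $P\in A(K^\ab)$ satisfy
$\log D(P)\ge c_4(\log B)^2$. Then there is a point
$Q\in\Lambda_0\cap\ZZ[G]P$ with $D(Q)>B$ and $\hhat(Q)\ll\hhat(P)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:clean} to $\Psi P$ with $S=\{\gp_0\}$, and call the
resulting point $Q'$. Take $Q=\Phi_{\gp_0}(\sigma_{\gp_0})Q'$ in case
(i) and $Q=q_{\gp_0}(1-\tau)Q'$ in case (ii). Lemmas~\ref{lem:cong}
and~\ref{lem:torsion} give the required properties.
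\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an integer $j\ge1/\epsilon$. Constants may now depend on $j$. Let
$c$ be a large constant, and put
$$
  h=\hhat(P)+1,\qquad X=\exp\bigl(c\,h^{1+1/j}\bigr).
$$
Let $S$ be the set of good primes of norm at most $X$, so that
$\Gamma(S)\ge\frac12c\,h^{1+1/j}$. Define
$$
  B_j=\exp\exp(c_3jX),\qquad
  \log B_{i-1}=c_4|S|(\log B_i)^2\quad(0\le i\le j).
$$
Then $\log\log B_{-1}\ll X$, and $\log B_i\ge c_2X^6$ for all $i$. We
claim that $D(P)<B_{-1}$.

Suppose not. Lemma~\ref{lem:start} gives $Q_0\in\Lambda_0$ with
$D(Q_0)>B_0$ and $\hhat(Q_0)\ll h$. Put
$M=64dj(16^j\hhat(Q_0)+1)$. Then $M\ll h$, with a constant independent
of $c$. We construct $Q_1,\ldots,Q_j\in\Lambda_0$ in turn, with
$D(Q_i)>B_i$ and $\hhat(Q_i)\le16^i\hhat(Q_0)$.

Given $Q_{i-1}$, apply Lemma~\ref{lem:clean} with $B=B_i$. It provides a
point $Q_i'=(1-\sigma)Q_{i-1}$ and a set $S'$. By
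Proposition~\ref{prop:unram}, the primes of $S'$ that are unramified in
$K(Q_i')$ have total weight $O(h)$. Since $c$ is large, the remaining
primes of $S'$ form a set $S_i$ with $\Gamma(S_i)\ge\Gamma(S)/4$. For
each $\gp\in S_i$ we have an element $\tau_{i,\gp}$, which is $\gp$-deep
for $Q_i'$, with $D((1-\tau_{i,\gp})Q_i')>B_i$.

Define $\omega_i$ and $e_i$ as in Proposition~\ref{prop:ram}.
Decomposing into characters and using \eqref{eq:omega}, we see that
$$
  \sum_{\gp\in S_i}\gamma_\gp\,\hhat\bigl(e_i(1-\tau_{i,\gp})v\bigr)
  \le M\hhat(v)\qquad\text{for all $v\in\Lambda\otimes\RR$.}
$$
Take $v=e_1\cdots e_{i-1}Q_i'$, and note that $1-\sigma$ multiplies
heights by at most $4$. We find some $\gp\in S_i$ for which
$Q_i=(1-\tau_{i,\gp})Q_i'$ satisfies
$$
  \hhat(e_1\cdots e_iQ_i)
  \le\frac{16M}{\Gamma(S)}\,\hhat(e_1\cdots e_{i-1}Q_{i-1}).
$$
This completes the construction.

All of the $\tau_{i,\gp}$ are $\gp$-deep for $Q_j$, because
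$Q_j\in\ZZ[G]Q_i'$. So Proposition~\ref{prop:ram} applies to $Q_j$ and
gives
$$
  \frac1{100d}\le\hhat(e_1\cdots e_jQ_j)
  \le\Bigl(\frac{16M}{\Gamma(S)}\Bigr)^j\hhat(Q_0)\ll c^{-j}.
$$
For large $c$ this is a contradiction, and the claim follows. Hence
$$
  \log\log\log16D(P)\ll\bigl(\hhat(P)+1\bigr)^{1+1/j}.
$$

This proves the theorem when $\hhat(P)\ge1$. When $\hhat(P)<1$, it shows
that $D(P)$ is bounded. Then $\Psi P$ is a nontorsion point of bounded
degree, by Lemma~\ref{lem:torsion}, and Northcott's theorem gives
$\hhat(P)\gg\hhat(\Psi P)\gg1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unram}]
By Theorem~\ref{thm:main} we have $\hhat(P)\gg1$. So we may assume that
$D(P)$ is large, and we may ignore the primes that are not good. Put
$X=(\log D(P))^{1/13}$. Lemma~\ref{lem:start} applies with
$\log B=c_2X^6$, and gives $Q\in\Lambda_0$ with $K(Q)\subset K(P)$. By
Proposition~\ref{prop:unram}, the sum in the theorem is
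$\ll\hhat(Q)+1\ll\hhat(P)$.
\end{proof}

\section{A Uniform Bound for Elliptic Curves}
\label{sec:uniform}

Implied constants in this section are absolute. We average local heights
over a large set of points, as in the work of Hindry and
Silverman~\cite{HS88,HS90}. Multiples of a point suffice when its degree
is small compared with the height of $j(E)$. Otherwise we use sums of
conjugates, which the next lemma counts.

\begin{lemma}\label{lem:sums}
There is an absolute integer $m$ such that, for every $Q\in E(K^\ab)$,
there are at least $D(Q)^5$ distinct sums
$\sigma_1Q+\cdots+\sigma_mQ$ with $\sigma_l\in G$.
\end{lemma}

\begin{proof}
Let $n\ge2$ and $a_1,\ldots,a_m\in\CC^*$, and consider the sums
$\sum a_l\zeta_l$ with $\zeta_l^n=1$. There are at least $m+1$ of them.
Each set $\{a_l\zeta:\zeta^n=1\}$ spans a $\QQ$-vector space of
dimension $\varphi(n)$. So if $m\ge6$, we can select
$\lfloor\varphi(n)/6\rfloor$ elements from each of the first six sets in
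such a way that all of the selected elements are linearly independent.
This produces $\lfloor\varphi(n)/6\rfloor^6$ distinct sums, which is at
least $n^5$ for large $n$. Hence, for a suitable $m$, there are at least
$n^5$ sums for every $n\ge2$.

Choose $\chi_1,\ldots,\chi_r\in\Xi(Q)$ generating
$\langle\Xi(Q)\rangle$, with none in the group generated by its
predecessors. Let $G_i$ be the common kernel of $\chi_1,\ldots,\chi_i$,
and let $n_i=[G_{i-1}:G_i]$. The point $\sum\sigma_lQ$ determines the
vector $(\sum_l\chi_i(\sigma_l))_{i\le r}$. Multiplying the $\sigma_l$
by elements of $G_{i-1}$ preserves the first $i-1$ entries and produces
at least $n_i^5$ values of the $i$th. So there are at least
$\prod n_i^5=D(Q)^5$ vectors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Replace $K$ by $K(E[15])$. This multiplies $d$ by a bounded factor, does
not change $s$, and gives $E$ good reduction wherever $j=j(E)$ is
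integral. We can then choose $\gp_0$ and $\gp_1$ above two of the first
$s+2$ rational primes, so their norms are at most $(s+2)^{2d}$.

If $\gp_0$ is unramified in $K(\Psi P)$, put
$Q=\Phi_{\gp_0}(\sigma_{\gp_0})\Psi P$. Otherwise some $\gp_0$-deep
element $\tau$ moves $\Psi P$, and we put $Q=q_{\gp_0}(1-\tau)\Psi P$.
By Lemmas~\ref{lem:cong} and~\ref{lem:torsion}, $Q$ is a nontorsion
point of $\Lambda_0$ with $\hhat(Q)\le(s+2)^{O(d)}\hhat(P)$. It
therefore suffices to prove that
\begin{equation}\label{eq:goal}
  \hhat(Q)\gg(s+1)^{-5}d^{-7}.
\end{equation}

Put $L=K(Q)$, $D=[L:K]=D(Q)$, and $J=1+h(j)$. Write
$\hhat=\sum n_w\lhat_w$, with the local heights normalized as
in~\cite[Chapter VI]{ATAEC}. For $N\ge2$ distinct points
$Q_1,\ldots,Q_N\in E(L)$, the estimates of Elkies and of Hindry and
Silverman (see~\cite{BP,HS90}) say that
$$
  \sum_{i\ne l}\lhat_w(Q_i-Q_l)
  \ge-O\bigl(N(\log^+|j|_w+\varepsilon_w\log N)\bigr),
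$$
where $\varepsilon_w$ is $1$ for infinite $w$ and $0$ for finite $w$.
Hence, for any set $W$ of places of $L$,
\begin{equation}\label{eq:average}
  4\max_i\hhat(Q_i)\ge\sum_{w\in W}n_w\min_{i\ne l}\lhat_w(Q_i-Q_l)
     -O\Bigl(\frac{J+\log N}{N}\Bigr).
\end{equation}
If the $Q_i$ lie in $\Lambda_0$ and $W$ is the set of places above
$\gp_0$, the sum is at least $(\log q_{\gp_0})/d$. So there is an
integer $N_0\ll d^2J$ such that, among any $N_0$ distinct points of
$\ZZ[G]Q$, one has height at least $1/(8d)$. Let $C'$ be a large
absolute constant.

\emph{Case 1: $J\le C'(s+1)$.} Using $Q,2Q,\ldots,N_0Q$, we get
$\hhat(Q)\ge1/(8dN_0^2)$, which implies \eqref{eq:goal}.

\emph{Case 2: $D^5\ge N_0$.} Using the sums in Lemma~\ref{lem:sums}, we
get $\hhat(Q)\ge1/(8dm^2)$.

\emph{Case 3: $J>C'(s+1)$ and $D^5<N_0$.} The places with $|j|_w>1$ have
$\sum n_w\le s+1$. So one of them satisfies $\log|j|_w\ge J/(2s+2)$. At
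this place $E(\bar L_w)\cong\bar L_w^*/q_w^\ZZ$, with
$\log|q_w^{-1}|_w=\log|j|_w+O(1)$. The explicit
formulas~\cite[VI.3.4, VI.4.2]{ATAEC} give
$$
  \lhat_w(u)\ge\frac12\,
  \mathbb B_2\Bigl(\frac{\log|u|_w}{\log|q_w|_w}\Bigr)
  \log|q_w^{-1}|_w-O(1),
$$
where $\mathbb B_2$ is the periodic second Bernoulli polynomial.

Among $Q,2Q,\ldots,6NQ$ there are $N$ points for which
$\log|u|_w/\log|q_w|_w$ lies in the same sixth of $\RR/\ZZ$. Since
$\mathbb B_2\ge1/36$ on $[-1/6,1/6]$ and $C'$ is large, their
differences satisfy $\lhat_w\gg J/(s+1)$. Also $n_w\ge1/(dD)$, and
$(J+\log N)/N\le2J/\sqrt N$. Take $W=\{w\}$ in \eqref{eq:average}, and
let $N$ be a large absolute multiple of $((s+1)dD)^2$. We obtain
$$
  N^2\hhat(Q)\gg\frac{J}{(s+1)dD},\qquad\text{so}\qquad
  \hhat(Q)\gg\frac{J}{((s+1)dD)^5}.
$$
Since $D^5<N_0\ll d^2J$, this proves \eqref{eq:goal}.
\end{proof}

\end{document}
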